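\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=8mm}
\def\H{\mathrm{H}}\def\PH{\mathrm{PH}}\def\BM{\mathrm{BM}}\def\IC{\mathrm{IC}}
\def\pure{\mathrm{pure}}\def\Fil{\mathrm{Fil}}\def\spe{\mathrm{sp}}\def\ch{\mathrm{ch}}
\def\Q{\mathbb{Q}}\def\C{\mathbb{C}}\def\A{\mathbb{A}}\def\T{\mathbb{T}}\def\GM{\mathbb{G}_m}
\def\g{\mathfrak{g}}\def\fX{\mathfrak{X}}\def\fY{\mathfrak{Y}}\def\fB{\mathfrak{B}}\def\fC{\mathfrak{C}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}\def\cG{\mathcal{G}}
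\def\cH{\mathcal{H}}\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}\def\cV{\mathcal{V}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Bun}{Bun}

\title{On the purity conjecture for character varieties of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a generic character variety of a punctured surface of any genus, for a reductive group $G$ of any type, and let $Y$ be its additive analog. We prove that the pure part of $\H^*(X)$ always surjects onto $\H^*(Y)$ as an algebra. The surjection is bijective below an explicit degree determined by the endoscopic groups of $G$, and we compute the dimension of its kernel in that degree. It follows that the purity conjecture holds for $G$ if and only if $G$ is of type $A$. The theorem of Schiffmann and Vasserot on twisted $GL_r$-character varieties is a consequence. The proof uses logarithmic connections, a cell decomposition and unipotent character sheaves.
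\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The purity conjecture}
Let $G$ be a connected complex reductive group with connected centre $Z$ and simply connected derived group. Every root system arises from such a group. Fix a Borel subgroup $B=TU$, with Weyl group $W$, roots $\Phi\supset\Phi^+$, flag variety $\cB$ and $N=|\Phi^+|$. Fix $g\geqslant0$ and $k\geqslant1$ such that
$$m=2g-2+k>0 .$$
A tuple $t\in T^k$ with product in $[G,G]$ is \emph{generic} if $\prod_jw_j(t_j)\notin[L,L]$ for all $w_j\in W$ and all proper Levi subgroups $L\supset T$. Generic tuples $\xi\in\mathfrak t^k$ are defined in the same way. For generic tuples of regular elements, set
\begin{align*}
X_t&=\Big\{(A_i,A_i',C_j)\in G^{2g}\times\prod_jG\cdot t_j\;;\;\prod_i[A_i,A'_i]\prod_jC_j=1\Big\}/\!\!/G,\\
Y_\xi&=\Big\{(x_i,y_i,r_j)\in\g^{2g}\times\prod_jG\cdot\xi_j\;;\;\sum_i[x_i,y_i]+\sum_jr_j=0\Big\}/\!\!/G,
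\end{align*}
and write $\H^n_\pure(X_t)=W_n\H^n(X_t,\Q)$. For $G=GL_r$ the Betti numbers of $Y_\xi$ are the coefficients of a Kac polynomial, and the purity conjecture of \cite{HLRV11} reads
\begin{equation}\label{eq:conj}
\dim\H^n_\pure(X_t)=\dim\H^n(Y_\xi)\quad\text{for all }n .
\end{equation}
Its original form \cite{HRV08} concerns the twisted character variety $M^B(r,d)$, which has a single, central, conjugacy class. Schiffmann and Vasserot \cite{SV} proved that form by means of the P=W theorem and BPS Lie algebras, and left the punctured case open. For general $G$, the points of $X_t$ and $Y_\xi$ over finite fields were counted in \cite{GKNW}. There the count of $Y_\xi$ is proposed as a reductive Kac polynomial, and the problem of extending the conjectures of \cite{HLRV11} is raised.

We compare the two sides of \eqref{eq:conj} for every $G$ and every genus. For a rank one local system $\kappa$ on $T\cap[G,G]$, let $\Phi_\kappa$ be the set of roots $\alpha$ such that $(\alpha^\vee)^*\kappa$ is trivial. This is the root system of an endoscopic group. Let $W_\kappa$ be its Weyl group and $N_\kappa=|\Phi_\kappa^+|$. Put
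$$c=c(G)=\min\{N-N_\kappa\;;\;\kappa\neq1,\ \Phi_\kappa\text{ has the same rank as }\Phi\}.$$
Thus $c=\infty$ exactly when all simple factors of $G$ are of type $A$. For the other irreducible root systems, the Borel--de Siebenthal classification gives the table below. In it, $\eta$ is the number of $\kappa$ attaining the minimum and $\nu=[W:W_\kappa]$. The integer $b$ is explained in Lemma~\ref{lem:numerics}.
$$\begin{array}{c|cccccccc}
\Phi&B_n\,(n\geqslant3)&C_n\,(n\geqslant2)&D_n\,(n\geqslant4)&E_6&E_7&E_8&F_4&G_2\\\hline
\Phi_\kappa&B_1B_{n-1}&D_n&D_2D_{n-2}&A_1A_5&A_1D_6&A_1E_7&C_4&A_2\\
c&2n-2&n&4n-8&20&32&56&8&3\\
\eta&n&1&\binom n2\ \ (3\text{ if }n=4)&36&63&120&3&2\\
\nu&n&2&n(n-1)&36&63&120&3&2\\
b&n-1&1&n(n-3)/2&15&35&84&2&1
\end{array}$$

\begin{theorem}\label{thm:main}
There is a homomorphism of evenly graded algebras
$$\spe:\H^*_\pure(X_t)\to\H^*(Y_\xi),$$
canonical up to the monodromy in $t$, with the following properties.
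\begin{enumerate}
\item It is surjective.
\item It is bijective in all degrees $<2mc$.
\item If $\Phi$ is irreducible and not of type $A$, its kernel in degree $2mc$ has dimension $\eta\,\nu^{k-1}-b^k$.
\end{enumerate}
\end{theorem}

The number in (c) is positive, so that (b) is sharp, except in type $C$ with $k=1$.

\begin{example}
In type $C_2$ with $g=0$ and $k=3$, both varieties have dimension $4$. The even Betti numbers of $Y_\xi$ are $1,6,20$ by \S\ref{sec:additive}. Those of $\H^*_\pure(X_t)$ are therefore $1,6,23$.
\end{example}

\subsection{Main ideas of the proof}
The map $\spe$ comes from the degeneration of $G$ to $\g$. As in \cite{SV}, the additive variety is thus seen as a local model at the trivial object. The rest of the argument is different, and uses neither P=W nor non-abelian Hodge theory.

\smallskip\noindent\textit{Step $1$.} We decompose the family of character varieties into cells, following Mellit's method for $GL_r$ \cite{Me}. See \cite{Su} for its extension to reductive groups by de Amorin and Su. The cells show that nontrivial monodromy in $t$ first appears in degree $2mc$, on a space of dimension $\eta\nu^{k-1}$. These classes reflect the endoscopic terms of the point count in \cite{GKNW}.

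\smallskip\noindent\textit{Step $2$.} We identify $\spe$ with pullback by a Riemann--Hilbert map, which in genus zero is the one considered in \cite{HLRV11}. Dimensional reduction over $\Bun_G$ then gives surjectivity.

\smallskip\noindent\textit{Step $3$.} We bound the monodromy invariant pure classes from above. Lusztig's two-sided cells filter the unipotent character sheaves by convolution ideals. We show that a cell carrying a single character sheaf contributes at most as much as its nilpotent orbit contributes on the additive side. Only such cells matter up to degree $2mc$.

\subsection{Some corollaries}
The first consequence is immediate. The other two are proved in \S\ref{sec:proof}.

\begin{corollary}
The inequality $\geqslant$ holds in \eqref{eq:conj} for all $G,g,k$. Equality holds if $G$ is of type $A$. For any other $G$, equality fails for every $g$ and every $k\geqslant2$ with $m>0$.
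\end{corollary}

\begin{corollary}[\cite{SV}]\label{cor:SV}
Let $g\geqslant1$, let $\gcd(r,d)=1$, and let $A_{S_g,r}$ be the Kac polynomial of the $g$-loop quiver. Then
$$\sum_j\dim\H^{2j}_\pure(M^B(r,d))\,q^j=q^{(g-1)r^2+1}A_{S_g,r}(q^{-1}).$$
\end{corollary}

Outside type $A$, discarding the classes with nontrivial monodromy does not repair the conjecture.

\begin{corollary}\label{cor:stable}
In the situation of Theorem~\ref{thm:main}(c), the monodromy invariant part of $\H^{2mc}_\pure(X_t)$ embeds in $\H^{2mc}(Y_\xi)$ with codimension $b^k$. In particular $\H^*(Y_\xi)$ is not generated by tautological classes, in contrast with the case of quivers \cite{MN,DH,SV}.
\end{corollary}

\subsection{What remains open}
We do not determine the kernel of $\spe$ above degree $2mc$. In particular, we do not decide \eqref{eq:conj} in type $C$ with one puncture.

\subsection{Plan of the paper}
The map $\spe$ is defined in \S\ref{sec:setup}. Step 1 is carried out in \S\ref{sec:cells}, and the additive side is studied in \S\ref{sec:additive}. Steps 2 and 3 occupy \S\ref{sec:RH} and \S\ref{sec:CS}. The theorem is proved in \S\ref{sec:proof}.

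\section{Character varieties and the specialization map}\label{sec:setup}

\subsection{Pure parts}
We use mixed Hodge modules \cite{Sa} on quotient stacks. If $K$ has weights $\geqslant0$, then $\H^n(\mathfrak M,K)$ has weights $\geqslant n$, and we call $W_n$ its pure part. This applies in particular to Borel--Moore homology. For a closed embedding $i:\mathfrak Z\to\mathfrak M$, the long exact sequence gives an exact sequence
\begin{equation}\label{eq:rightexact}
\H^*_\pure(\mathfrak Z,i^!K)\to\H^*_\pure(\mathfrak M,K)\to\H^*_\pure(\mathfrak M\smallsetminus\mathfrak Z,K)\to0 .
\end{equation}

We also use the invariant cycle theorem in the following form. In a smooth family over a smooth base, with locally constant cohomology, the pure part is a semisimple local system, and its invariant classes are the restrictions of the pure classes of the total space. To see this, compactify the fibres over a dense open subset of the base, apply \cite[4.1.1, 4.2.6]{De}, and extend by \eqref{eq:rightexact}.

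\subsection{The two families}
Let $\widetilde G=G\times^BB$ and $\widetilde\g=G\times^B\mathfrak b$, with their maps to $T$ and $\mathfrak t$. The equations of the introduction define closed substacks
$$\fX\subset(G^{2g}\times\widetilde G^k)/G,\qquad\fY\subset(\g^{2g}\times\widetilde\g^k)/G$$
of expected dimension $m\dim G$. They map to the torus $S=\{t\in T^k\,;\,\prod t_j\in[G,G]\}$ and to its Lie algebra $\mathfrak s$. We write $\PH^j(\fX)$ and $\PH^j(\fY)$ for the pure Borel--Moore homology in degree $2(m\dim G-j)$, and we call $j$ the codimension. Both are modules over the \emph{tautological ring} $\H^*_G(\cB^k)$.

A solution with generic eigenvalues lies in no proper parabolic subgroup or subalgebra, so its stabilizer in $G/Z$ is finite. The cokernel of the differential of the equation is dual to the Lie algebra of this stabilizer. Hence both families are smooth over the generic loci $S^\circ$ and $\mathfrak s^\circ$, compare \cite[\S3]{GKNW}. For regular $t$ we have $\H^*(\fX_t)=\H^*(X_t)\otimes\H^*(\mathrm B(G/[G,G]))$, and likewise for $\fY_\xi$. It is therefore equivalent to prove Theorem~\ref{thm:main} for $\fX_t$ and $\fY_\xi$.

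\subsection{Specialization}
For a group $H$, let $H^{(n)}\to\A^1$ be the pullback by $s\mapsto s^n$ of the deformation to the normal cone of $1\in H$. Its fibres are $H$ for $s\neq0$ and $\mathrm{Lie}\,H$ for $s=0$, and $\exp(s^nx)$ tends to $x$ as $s\to0$. The commutator extends to a map $G^{(1)}\times G^{(1)}\to G^{(2)}$, which is the bracket at $s=0$. So our equation defines a subscheme
$$\cV\subset\cM=(G^{(1)})^{2g}\times(G\times^BB^{(2)})^k ,$$
where products are taken over $\A^1$. The stack $\cV/G$ is $\fX\times\GM$ over $s\neq0$ and $\fY$ over $s=0$. The map $\cV\to S^{(2)}$ is smooth over the generic locus. Denote its fibres by $V_t$ and $V_\xi$.

Let $G_c\subset G$ be a maximal compact subgroup, and let $\Gamma\subset V_\xi$ be a compact $G_c$-equivariant deformation retract. By smoothness, the inclusion of $\Gamma$ deforms to equivariant maps $\Gamma\to V_t$, where $t=\exp(s^2\xi)$ and $s>0$ is small. These maps are unique up to homotopy, and pullback defines an algebra map
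$$\spe:\H^*(\fX_t)\to\H^*(\fY_\xi).$$
For other generic $t$ we use parallel transport, see Proposition~\ref{prop:cells}.

There is also the usual specialization $\spe:\PH^j(\fX)\to\PH^j(\fY)$. One extends a class from $\fX\times\GM$ to $\cV/G$ by \eqref{eq:rightexact}, and takes its Gysin restriction to $s=0$. This map commutes with proper pushforward, with smooth and refined Gysin pullbacks, and with tautological classes. The two maps $\spe$ are compatible with restriction to generic fibres.

\subsection{Two numerical facts}
For a nilpotent element $e$, let $\cO_e$ be its orbit, $Z(e)\subset G$ its centralizer and $\cB_e$ its Springer fibre. Put $d_e=\frac12\dim\cO_e=N-\dim\cB_e$.

\begin{lemma}\label{lem:numerics}\hfill
\begin{enumerate}
\item If $d_e<c$, then $\cO_e$ is special and $Z(e)$ is connected.
\item If $\Phi$ is irreducible and not of type $A$, exactly one orbit has $d_e=c$. It is not special, $Z(e)$ is connected, and $\cB_e$ has $b$ irreducible components.
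\item If $P\neq G$ is parabolic with Levi factor $L$ and $c(L)<\infty$, then $c(G)<c(L)+\dim G/P$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b) we may assume that $\Phi$ is irreducible. As $Z$ is connected, $\pi_0Z(e)$ can be computed in the adjoint group. We use the tables in \cite[Ch.~13]{Ca}. In type $A$, every orbit satisfies (a). In types $B,C,F,G$, the minimal nonzero orbit has $d_e=c$. In the remaining types, the nonzero orbits concerned are:
$$\begin{array}{c|c|c}
&d_e<c&d_e=c\\\hline
D_n&(3,1^{2n-3})\text{ and some }(2^{2i},1^{2n-4i})&(3,2^2,1^{2n-7})\\
E_6,\ E_8&A_1,\ 2A_1&3A_1\\
E_7&A_1,\ 2A_1,\ (3A_1)''&(3A_1)'
\end{array}$$
In each case $b$ is the dimension of the Springer representation of the orbit with $d_e=c$.

For (c), take a local system realizing $c(L)$, and let $\kappa$ be a general extension of it to $T\cap[G,G]$. Then $\Phi_\kappa\subset\Phi_L$, so $N-N_\kappa=c(L)+\dim G/P$. Moreover $\Phi_\kappa$ is neither a Levi subsystem nor of full rank. By Borel--de Siebenthal theory, it is strictly contained in some $\Phi_{\kappa'}\neq\Phi$ of full rank.
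\end{proof}

\section{Cells and endoscopic classes}\label{sec:cells}

\subsection{Bruhat strata}
Let $M=G^{2g}\times\widetilde G^{k-1}$ and $\mu=\prod_i[A_i,A_i']\prod_{j<k}C_j:M\to G$. Then $\fX=\mu^{-1}(B)/B$, and $t_k^{-1}$ is the $T$-component of $\mu$. Prescribing the Bruhat cells $v_i,v_i'$ of $A_i,A_i'$ and the Bruhat cell $w_j$ of the $j$th flag defines $B$-stable strata $M_{\mathbf w}\subset M$. Let $\T$ be the variety of tuples $\tau=(a_i\in v_iT,\ a_i'\in v_i'T,\ t_1,\dots,t_{k-1}\in T)$. There is a natural map $M_{\mathbf w}\to\T$. Put
$$n(\tau)=\prod_i[a_i,a_i']\prod_{j<k}w_j(t_j).$$

Choose reduced words, called \emph{blocks}, for the $2m+2$ elements
\begin{equation}\label{eq:blocks}
v_1,\ v_1',\ v_1^{-1},\ v_1'^{-1},\ \dots,\ w_1,\ w_1^{-1},\ \dots,\ w_{k-1},\ w_{k-1}^{-1}.
\end{equation}
Let $s_1\cdots s_\ell$ be their concatenation, with simple roots $\alpha_j$. Put $\sigma_j=s_1\cdots s_j$ and $\gamma_j=\sigma_{j-1}\alpha_j$. Inside the $SL_2$ of $\alpha_j$, take $\dot s_j=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $x_j(z)=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$. Set $\dot\sigma_j=\dot s_1\cdots\dot s_j$ and $\beta(z)=\prod_jx_j(z_j)\dot s_j$ for $z\in\A^\ell$.

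\begin{lemma}\label{lem:coord}
For some $p,p'$ there is an isomorphism $M_{\mathbf w}\times\A^p\cong\T\times\A^\ell\times\A^{p'}$ over $\T$, under which $\mu U=\beta(z)\,\dot\sigma_\ell^{-1}n(\tau)\,U$.
\end{lemma}

\begin{proof}
At the cost of affine space factors, write $A=u_1au_2$ and $A'=u_3a'u_4$ for each handle. For each puncture write the flag as $u\dot wB$, and write $C=u\dot wtu'\dot w^{-1}u^{-1}$. Here all the $u$'s are free variables in $U$. Insert one more free variable $u_0\in U$ in front of each factor $[A,A']$ or $C$. Conjugation by $U$ lifts to these parameters, so after a change of variables this insertion does not alter $\mu U$. The factors now read
$$(u_0u_1)\,a\,(u_2u_3)\,a'\,(u_4u_2^{-1})\,a^{-1}(u_1^{-1}u_4^{-1})\,a'^{-1}\cdot u_3^{-1},\qquad(u_0u)\,\dot wt\,(u')\,\dot w^{-1}\cdot u^{-1}.$$
The bracketed terms and the last term are independent coordinates, and the last term is absorbed by the next $u_0$. So $\mu U$ is an alternating product of free elements of $U$ and of the lifts $a,a',a^{-1},a'^{-1},\dots,\dot wt,\dot w^{-1}$ of \eqref{eq:blocks}. For a reduced word $y=s_1\cdots s_l$, every element of $U\dot yU$ is uniquely of the form $x_1(z_1)\dot s_1\cdots x_l(z_l)\dot s_l\,u$. Apply this from left to right, moving the torus elements to the right.
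\end{proof}

The stratum $M_{\mathbf w}$ has codimension $(m+1)N-\ell/2$. Hence a class of dimension $i$ in $\beta^{-1}(B)$ corresponds to a class on $\mu^{-1}(B)$ of codimension
\begin{equation}\label{eq:codim}
mN+\ell/2-i .
\end{equation}

\subsection{Cells}
We recall Deodhar's decomposition \cite{Deo} of $\beta^{-1}(B)$. Suppose that the product of the first $j-1$ factors of $\beta$ lies in $U\dot pU$, where $\dot p\in N_G(T)$ lifts $p\in W$. If $p\alpha_j>0$, the next partial product lies in $U\dot p\dot s_jU$ for every $z_j$. If $p\alpha_j<0$, there is a coordinate $\zeta_j=z_j+f(z_1,\dots,z_{j-1})$ such that it lies in $U\dot p\dot s_jU$ when $\zeta_j=0$, and in $U\dot p\alpha_j^\vee(\zeta_j)U$ otherwise.

For $J\subset\{1,\dots,\ell\}$, put $p_j=\prod_{i\leqslant j,\,i\notin J}s_i$. The cells of $\beta^{-1}(B)$ are thus indexed by the sets $J$ such that
\begin{equation}\label{eq:adm}
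p_{j-1}\alpha_j<0\ \text{ for all }j\in J,\qquad p_\ell=1 .
\end{equation}
The cell of $J$ is $\GM^J\times\A^{(\ell-|J|)/2}$. By \eqref{eq:codim} its codimension is $mN-|J|/2$. On this cell, Lemma~\ref{lem:coord} gives
\begin{equation}\label{eq:phi}
t_k^{-1}=\varphi(\zeta,a,a')\prod_{j<k}w_j(t_j),\qquad\varphi=\prod_{j\in J}\rho_j(\zeta_j)\prod_i[a_i,a_i'].
\end{equation}
Here $\rho_j(\zeta)=\gamma_j^\vee(\zeta)\,\dot\sigma_{j-1}\dot s_j^{-1}\dot\sigma_{j-1}^{-1}$ is a lift of $s_{\gamma_j}$ to the $SL_2$ of $\gamma_j$. The map $\varphi$ takes values in $T\cap[G,G]$, and it is a translate of a homomorphism of tori.

\begin{proposition}\label{prop:cells}
The spaces $\H^n(\fX_t)$ are of Hodge--Tate type and form a local system on $S^\circ$. Its simple constituents are trivial for $n<2mc$. If $\Phi$ is irreducible and $n=2mc$, the nontrivial constituents all lie in the pure part, and their total rank is $\eta\nu^{k-1}$.
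\end{proposition}

\begin{proof}
We first show that $\varphi^*\kappa$ is trivial if and only if
\begin{equation}\label{eq:kappa}
\gamma_j\in\Phi_\kappa\ \text{ for all }j\in J,\qquad v_i,v_i'\in W_\kappa\ \text{ for all }i.
\end{equation}
Extend $\kappa$ to $\tilde\kappa$ on $T$. Since $Z$ is connected, the stabilizer of $\tilde\kappa$ in $W$ is $W_\kappa$, by Steinberg's theorem. Vary the coordinates in \eqref{eq:phi} from left to right. Triviality in $\zeta_j$ means that $\gamma_j\in\Phi_\kappa$. Triviality in $a$ and then in $a'$ means that $vv'v^{-1}$ and $vv'$ fix $\tilde\kappa$. These two elements generate $\langle v,v'\rangle$, which proves the claim.

Suppose that \eqref{eq:kappa} holds with $\Phi_\kappa$ contained in the root system of a proper Levi subgroup $L$. Then $\varphi$ takes values in $[L,L]$, so the cell lies over $S\smallsetminus S^\circ$. This happens whenever $\varphi$ is not surjective: pull back a local system of infinite order by a nontrivial character that is constant on the image of $\varphi$.

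For every other cell, \eqref{eq:phi} shows that the fibres over $S$ are products of an affine space and a coset of a diagonalizable group. Their compactly supported cohomology forms a Hodge--Tate local system on $S$. It is a sum of copies of the pullbacks of the $\kappa$ satisfying \eqref{eq:kappa} under $t\mapsto t_k\prod_{j<k}w_j(t_j)$. Each such $\kappa$ occurs once in the top degree, and $\Phi_\kappa$ has full rank. The first assertion follows from the long exact sequences of the decomposition, Poincar\'e duality, and the Leray spectral sequence of $\fX_t\to\mathrm BB$.

Now fix $\kappa$. We bound the codimension of the cells satisfying \eqref{eq:kappa}. Call the $j$th letter \emph{integral} if $\gamma_j\in\Phi_\kappa$. A block is a reduced word, so it has at most $N_\kappa$ integral letters. Call it \emph{full} if it has exactly $N_\kappa$. By \eqref{eq:adm}, the set $J$ meets neither the first block nor the last. Hence $|J|\leqslant2mN_\kappa$, and the codimension is at least $m(N-N_\kappa)$.

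Equality means that the $2m$ middle blocks are full and that $J$ is the set of their integral letters. We determine when such a $J$ satisfies \eqref{eq:adm}. We have $p_j=y_j\sigma_j$ with $y_j\in W_\kappa$. The positive system $\Psi=\Phi_\kappa\cap p_j\Phi^+$ is constant along the middle blocks, since there $p_j$ changes only at non-integral letters. Across a full block, $y_j^{-1}\Psi=\Phi_\kappa\cap\sigma_j\Phi^+$ changes sign. So $y_j$ is multiplied on the left by the longest element of $(W_\kappa,\Psi)$. That element is thereby written as a product of reflections in the roots $p_{j-1}\alpha_j$ with $j\in J$. These roots are simple in $\Psi$, so every simple root of $\Psi$ occurs among them. The sign condition in \eqref{eq:adm} therefore says that $\Psi\subset-\Phi^+$, that is, that the first block is full.

Given \eqref{eq:kappa}, all blocks before the last are full if and only if every $v_i$ and $v_i'$ is the longest element of $W_\kappa$ and $w_j^{-1}\Phi_\kappa^+\subset-\Phi^+$ for every $j$. In that case $\sigma_\ell=y_\ell=1$, so $p_\ell=1$. Hence exactly $[W:W_\kappa]^{k-1}$ cells satisfy \eqref{eq:kappa} and have codimension $m(N-N_\kappa)$.

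A cell of codimension $j$ contributes only to degrees $\geqslant2j$, and its contribution in degree $2j$ is pure. So nontrivial constituents begin in degree $2mc$, with the cells just counted. None of them cancels in the long exact sequences. Indeed, in compactly supported cohomology there is no nontrivial constituent in the next higher degree, and the next lower degree has smaller weights. Finally, passing to $B$-equivariant cohomology does not change the nontrivial constituents of lowest degree.
\end{proof}

\begin{corollary}\label{cor:strict}
The map $\spe:\H^*(\fX_t)\to\H^*(\fY_\xi)$ is strictly compatible with the weight filtrations.
\end{corollary}

\begin{proof}
Restrict $\cV/\!\!/G$ to an algebraic curve in $S^{(2)}$ meeting $\mathfrak s$ transversally at $\xi$. Then $\spe$ is Poincar\'e dual to the canonical map from $\H^*_c(Y_\xi)$ to the nearby cycles of the local system $\H^*_c(X_t)$. It is thus a morphism for the limit mixed Hodge structure \cite{Sa}. The graded pieces $\mathrm{gr}^W$ of this local system are polarizable of type $(p,p)$, so they have finite monodromy. Hence the limit weight filtration is the ordinary one.
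\end{proof}

\section{The additive character variety}\label{sec:additive}

\subsection{Dimensional reduction}
We need an affine variant of Davison's dimensional reduction \cite{Da}. Let $\fB$ be a smooth stack, and let $f:E\to F$ be an affine map from an affine bundle to a vector bundle over $\fB$. Assume that $f^{-1}(0)\to\fB$ is surjective. Let $I\subset F^\vee$ be the annihilator of the image of $f$.

\begin{lemma}\label{lem:dimred}
There is an $\H^*(\fB)$-linear isomorphism between the Borel--Moore homology of $f^{-1}(0)$ in expected codimension $j$ and that of $I$ in dimension $\dim\fB-j$. It respects purity and commutes with pullback to smooth analytic charts of $\fB$.
\end{lemma}

\begin{proof}
The locus $\{\langle\theta,f(v)\rangle=1\}\subset E\times_\fB F^\vee$ is an affine bundle both over $E\smallsetminus f^{-1}(0)$ and over $F^\vee\smallsetminus I$. Hence $\H^*(E,E\smallsetminus f^{-1}(0))\cong\H^*(F^\vee,F^\vee\smallsetminus I)$.
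\end{proof}

Apply this to $\fY$ over $\fB_0=(\g^g\times\cB^k)/G$, the equation being linear in $(y,r)$. We get
$$I_0=\{(x_i,B_j,\theta)\;;\;[x_i,\theta]=0,\ \theta\in\mathfrak n_j\}/G,$$
where $\mathfrak n_j$ is the nilradical of $\mathrm{Lie}\,B_j$. The stratum $\theta\in\cO_e$ is $(\mathfrak z(e)^g\times\cB_e^k)/Z(e)$, of dimension $\dim\fB_0-md_e$. The homology of $\cB_e$ is even and pure \cite{DLP}. It follows that $\H^\BM_*(\fY)=\PH^*(\fY)$, and that this space is filtered with subquotients $\H^{\BM,Z(e)}_*(\cB_e^k)$ beginning in codimension $md_e$.

Let $\Fil^*\subset\PH^*(\fY)$ be the submodule coming from the orbits with $d_e<c$. Put
$$p_e(u)=\sum_i\dim\H_{2(\dim\cB_e-i)}(\cB_e)\,u^i,\qquad r_e(u)=\sum_i\dim\H^{2i}(\mathrm BZ(e))\,u^i .$$
By Lemma~\ref{lem:numerics} we have
\begin{equation}\label{eq:Fil}
\sum_j\dim\Fil^j\,u^j=\sum_{d_e<c}u^{md_e}\,p_e(u)^k\,r_e(u).
\end{equation}
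Moreover $\Fil^j=\PH^j(\fY)$ for $j<mc$. If $\Phi$ is irreducible, then $\Fil^{mc}$ has codimension $b^k$ in $\PH^{mc}(\fY)$.

\subsection{The semistable locus}
Choose regular dominant characters $\chi_j$ of $T/Z$ such that $\sum_j\langle w_j\chi_j,\varpi^\vee\rangle\neq0$ for all $w_j\in W$ and all fundamental coweights $\varpi^\vee$. They define an ample $G/Z$-linearized line bundle on $\cM$. A point fixed by a nontrivial cocharacter is also fixed by a conjugate of some $\varpi^\vee$, so it is unstable. Hence all semistable points are stable, and $\fY^{ss}\to\mathfrak s$ is smooth. Points with generic eigenvalues are stable, since no nontrivial cocharacter has a limit on them. The next lemma adapts an argument of Crawley-Boevey, Van den Bergh and Nakajima \cite{CBVdB}.

\begin{lemma}\label{lem:ss}
For generic $\xi$, the restriction $\H^*(\fY^{ss})\to\H^*(\fY_\xi)$ is bijective, and both sides are pure. In particular $\PH^*(\fY)\to\H^*(\fY_\xi)$ is surjective.
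\end{lemma}

\begin{proof}
Let $\mathfrak N_0\subset\mathfrak N\subset\fY^{ss}$ be the preimages of $0$ and of $\C\xi$. Scale $(x,y,r)$ with weights $(1,1,2)$. The three GIT quotients are projective over affine cones, and they have the same fibre over the vertex. So the three smooth stacks have the same cohomology, and it is pure.

The normal bundle of $\mathfrak N_0$ in $\mathfrak N$ is trivial, so the Gysin map vanishes. Scaling with weights $(0,1,1)$ gives $\mathfrak N\smallsetminus\mathfrak N_0\cong\fY_\xi\times\GM$. We obtain exact sequences
$$0\to\H^n(\mathfrak N)\to\H^n(\fY_\xi)\oplus\H^{n-1}(\fY_\xi)(-1)\to\H^{n-1}(\mathfrak N_0)(-1)\to0 .$$
Thus $\mathfrak N$ and $\fY_\xi$ have the same Betti numbers. By weights, $\H^n(\mathfrak N)$ embeds in the first summand. The last assertion follows from \eqref{eq:rightexact}.
\end{proof}

\subsection{The unstable locus}
For a Levi subgroup $L$, we write $\fX_L,\fY_L,\cV_L,\cM_L$ for the objects attached to $L$. Note that $L$ satisfies our standing assumptions on $G$.

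\begin{lemma}\label{lem:unstable}
Fix $j$. Assume that $\spe:\PH^i(\fX_L)\to\PH^i(\fY_L)$ is surjective for $i=j-m\dim G/P$, for every proper parabolic subgroup $P=LU_P$. Then every class in the kernel of $\PH^j(\fY)\to\H^{2j}(\fY_\xi)$ is the specialization of a class in the kernel of $\PH^j(\fX)\to\H^{2j}(\fX_t)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ss}, the first kernel comes from the unstable locus. Classes on the unstable locus of $\fX$ vanish on $\fX_t$. By \eqref{eq:rightexact}, it thus suffices to show that $\spe$ is surjective, in codimension $j$, on each unstable stratum of the Kempf--Ness stratification \cite{Ki} of $\cM$.

Such a stratum has the form $G\times^P\cM_P^\circ$. Here $\cM^\circ_P$ is the attracting set, for a cocharacter defining $P$, of an open subset $\cM_L^\circ$ of a fixed component $\cM_L$. The map $\cM_P^\circ\to\cM_L^\circ$ is smooth. Inside the preimage of $\cV_L^\circ=\cV_L\cap\cM_L^\circ$, the subscheme $\cV_P^\circ=\cV\cap\cM_P^\circ$ is cut out by an equation with values in $U_P^{(2)}$. We get a refined pullback from $\cV_L^\circ/L$ to $\cV_P^\circ/P$. It commutes with $\spe$ and raises the codimension by $m\dim G/P$.

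At $s=0$ this pullback is bijective. Indeed, take a point of $\cV_L^\circ$. The cokernel of the differential of the equation along the fibre is dual to a space of elements of the opposite nilradical $\mathfrak n_P^-$ which fix the point. The stabilizer of the point lies in $P$, so this cokernel is zero. Hence $\cV_P^\circ\to\cV_L^\circ$ is smooth at $s=0$. Its fibres are contracted to points by the cocharacter, so they are affine spaces. We conclude by the hypothesis and \eqref{eq:rightexact}.
\end{proof}

\section{Restriction around the trivial connection}\label{sec:RH}

The aim of this section is the following statement.

\begin{proposition}\label{prop:surj}
The map $\spe:\H^*(\fX_t)\to\H^*(\fY_\xi)$ is surjective.
\end{proposition}

\subsection{Logarithmic connections}
Fix a smooth projective curve $\Sigma$ of genus $g$ with distinct points $o_1,\dots,o_k$. Choose a quasi-compact open substack of $\Bun_G$ containing the trivial bundle. Let $\fB$ classify a bundle $\cE$ in it together with Borel reductions $B_j$ at the $o_j$. Let $\fC\to\fB$ classify connections with logarithmic poles at the $o_j$ and residues in $\mathrm{Lie}\,B_j$.

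Take an effective divisor $D$, disjoint from the $o_j$, such that $\H^1(\ad\cE\otimes\Omega^1(D))=0$ on $\fB$. Allowing extra poles bounded by $D$ gives an affine bundle over $\fB$. In it, $\fC$ is the zero locus of the polar part along $D$. By Serre duality, the annihilator of the linear part of this affine map is
$$I=\{(\cE,B_j,\theta)\;;\;\theta\in\H^0(\ad\cE),\ \theta(o_j)\in\mathfrak n_j\}.$$
Such a $\theta$ is nilpotent, so it lies in the nilradical of some Borel reduction of $\cE$. The Atiyah class of $\cE$ comes from this reduction, hence it pairs to zero with $\theta$. Therefore $\fC\to\fB$ is surjective, and Lemma~\ref{lem:dimred} applies.

\subsection{A chart}
Let $\omega_1,\dots,\omega_g$ be a basis of holomorphic $1$-forms. For $x\in\g^g$, write also $x=\sum_ix_i\overline\omega_i$, and let $\cE_x$ be the trivial smooth bundle with the operator $\overline\partial+x$. On a small $G_c$-stable ball $\Omega\subset\g^g$, this is a $G_c$-equivariant smooth analytic chart of $\Bun_G$. Since $dx=0$, the logarithmic connections on $\cE_x$ are the operators $d+x+\phi$, where the $(1,0)$-form $\phi$ satisfies
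\begin{equation}\label{eq:flat}
\overline\partial\phi+[x,\phi]+\sum_jr_j\delta_{o_j}=0 .
\end{equation}
The residues are $-r_j/2\pi i$. Put $y_i=\int\overline\omega_i\wedge\phi$.

\begin{lemma}\label{lem:chart}
For small $\Omega$, the map $\phi\mapsto(y,r)$ identifies the pullbacks of $\fC$ and $\fY$ to $\Omega\times\cB^k$. The pullbacks of $I$ and $I_0$ also coincide.
\end{lemma}

\begin{proof}
Let $\mathrm{vol}$ be a volume form of mass one. Replace the right hand side of \eqref{eq:flat} by $\lambda\,\mathrm{vol}$, with $\lambda\in\g$ unknown. For $x=0$ and given $(y,r)$, Hodge theory gives a unique solution $(\phi,\lambda)$. The same holds for small $x$, with holomorphic dependence on $x$, because $[x,-]$ is a small bounded operator $L^p\to W^{-1,p}$ for $1<p<2$. Integration gives $\lambda=\sum[x_i,y_i]+\sum r_j$. This proves the first claim.

A constant $\theta$ commuting with the $x_i$ is a holomorphic section of $\ad\cE_x$. So $I_0\subset I$ over the chart. The fibres have the same dimension by the first claim and the Riemann--Roch theorem.
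\end{proof}

The scaling $(x,y)\mapsto(\lambda x,\lambda^{-1}y)$ shows that restricting $x$ to $\Omega$ does not change the $G_c$-equivariant Borel--Moore homology of $\fY$ or $I_0$. We obtain a restriction map $\H^\BM_*(\fC)\to\H^\BM_*(\fY)$.

\begin{lemma}\label{lem:extend}
The map $\H^\BM_*(\fC)\to\H^\BM_*(\fY)$ is surjective.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dimred}, we may consider $\H^\BM_*(I)\to\H^\BM_*(I_0)$ instead. Let $I_e\subset I$ be the locally closed substack where $\theta$ takes all its values in $\cO_e$. Over the chart it is the stratum $I_{0,e}$ of $I_0$. It suffices to lift every class on $I_{0,e}$ to a pure class on $I_e$. Indeed, the lift extends to the closure of $I_e$ by \eqref{eq:rightexact}, and we conclude by induction on the orbits.

The stack $I_e$ is a fibration with fibre $\cB_e^k$ over an open substack of $\Bun_{Z(e)}$. Let $Z^0$ be the neutral component of $Z(e)$. The classes on $I_{0,e}$ form the $\pi_0Z(e)$-invariant part of $\H^{\BM,Z^0}_*(\cB_e^k)$. By parity, the latter space is a quotient of the pure space $\H_*^{\BM,Z^0}(\cB_e)^{\otimes k}$. Pull back classes of this tensor power along the evaluation map $\Bun_{Z^0}\to(\mathrm BZ^0)^k$ at the points $o_j$, which is a morphism of smooth stacks. Then push them forward along the finite \'etale map $\Bun_{Z^0}\to\Bun_{Z(e)}$. Over the chart, this amounts to the above quotient map followed by summation over $\pi_0Z(e)$. So we obtain all classes on $I_{0,e}$.
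\end{proof}

\subsection{Proof of Proposition~\ref{prop:surj}}
For small $s$, Lemma~\ref{lem:chart} attaches to $(x,y,r)\in\Gamma$ the connection with coordinates $(sx,sy,s^2r)$. Its residues are non-resonant. Taking monodromy gives an equivariant map $\mathrm{RH}_s:\Gamma\to V_t$, where $t=\exp(s^2\xi)$.

Away from the poles, the connection form is $s\alpha+O(s^2)$. Here $\alpha$ is the harmonic form with $(0,1)$-part $x$ and $\int\overline\omega_i\wedge\alpha=y_i$. So the monodromy along a handle loop is $\exp(-s\oint\alpha+O(s^2))$. The monodromy around $o_j$ is conjugate to $\exp(s^2r_j)$ by an element $1+O(s)$. Hence $\mathrm{RH}_s$, viewed as a map to $\cV$, extends continuously to $s=0$. The limit fixes $r$ and replaces $(x,y)$ by the periods of $-\alpha$. By Riemann's bilinear relations, it is the restriction of an automorphism of $V_\xi$. Thus $\mathrm{RH}_s^*$ equals $\spe$, up to an automorphism of the target.

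Fix $s$, and choose a compact $G_c$-equivariant deformation retract $\Gamma'\subset V_t$ containing $\mathrm{RH}_s(\Gamma)$. Deligne's extension with exponents $-s^2\xi_j/2\pi i$ defines a family of logarithmic connections over $\Gamma'$. By compactness it lies in $\fC$, provided $\fB$ was chosen large enough. The stack $\fC$ is smooth of the expected dimension along this family: obstructions are dual to flat sections $\theta$ with $\theta(o_j)\in\mathfrak n_j$, and all flat sections are central.

A Borel--Moore class on $\fC$ therefore pulls back to a class in $\H^*_{G_c}(\Gamma')=\H^*(\fX_t)$. By construction, $\mathrm{RH}_s^*$ of this pullback is the image of the class under
$$\H^\BM_*(\fC)\to\H^\BM_*(\fY)\to\H^*(\fY_{s^2\xi})\cong\H^*(\fY_\xi).$$
This composite is surjective by Lemmas~\ref{lem:extend} and~\ref{lem:ss}.\qed

\section{Character sheaves and an upper bound}\label{sec:CS}

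\begin{proposition}\label{prop:bound}
We have $\dim\PH^j(\fX)\leqslant\dim\Fil^j$ for $j<mc$. If $\Phi$ is irreducible, this also holds for $j=mc$.
\end{proposition}

The proof occupies this section.

\subsection{Pure morphisms}
For complexes $F$ of weights $\leqslant0$ and $K$ of weights $\geqslant0$, put
$$[F,K]=\bigoplus_nW_n\Hom^n(F,K),$$
where $\Hom^n$ is taken between the underlying constructible complexes. Composition preserves these spaces. In Hilbert series, $u$ has cohomological degree $2$.

\begin{lemma}\label{lem:weights}
Let $\cC$ be the category of complexes whose perverse constituents lie in a given set. For $K\in\cC$ of weights $\geqslant0$, there are maps $K^1\to K^0\to K$, with $K^0,K^1\in\cC$ pure of weight $0$, such that
$$[F,K^1]\to[F,K^0]\to[F,K]\to0$$
is exact for all $F$. Dually, if $F\in\cC$, then every element of $[F,K]$ factors through a pure object of $\cC$.
\end{lemma}

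\begin{proof}
In the derived category of mixed Hodge modules, there are no morphisms of positive degree between pure complexes of weight $0$. So the weights define a weight structure on $\cC$ \cite[Thm.~4.3.2]{Bo}. This gives a triangle $K'\to K^0\to K$ with $K^0$ pure and $K'$ of weights $\geqslant0$. As $\Hom^{n+1}(F,K')$ has weights $>n$, the sequence $[F,K']\to[F,K^0]\to[F,K]\to0$ is exact. Now repeat with $K'$.
\end{proof}

We work on $G/G$, with the $!$-convolution $*$ and its unit $\delta$. Let $\cG$ and $\cH$ be the $!$-pushforwards of the dualizing complexes under $\widetilde G\to G$ and under the commutator $G^2\to G$. Then $\cG$ is pure of weight $0$, and base change gives
$$\PH^*(\fX)=[F_M,\cG],\qquad F_M=\mu_!\omega_M=\cH^{*g}*\cG^{*(k-1)}.$$

\subsection{Springer theory}
Restriction to a neighbourhood of $1\in G$ identifies $[\cG,\cG]$ with the Ext algebra $\H^*_T\rtimes W$ of the Grothendieck sheaf on $\g$. Indeed, on both sides the Steinberg variety has strata indexed by $W$, and the pure homology of each stratum is free of rank one over $\H_T^*$. Similarly $[\delta,\cG]$ agrees with its Lie algebra analog. After Fourier transform, these spaces are computed on $\g/G$, with the Springer sheaf in place of $\cG$ and the constant sheaf in place of $\delta$, see \cite[Ch.~8]{CG}.

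Order the orbits with $d_e<c$ totally, by nondecreasing dimension. For each of them, let $\cA_e$ be the summand of $\cG$ corresponding to $\IC(\cO_e)$. Call a morphism \emph{lower} if it is a sum of composites of pure morphisms through objects $\cA_{e'}$ with $e'<e$. Put
$$E_e(F,K)=[F,K]/(\text{lower morphisms}),\qquad E_e(F)=E_e(F,\cA_e),\qquad R_e=E_e(\cA_e),$$
and let $h_e(F)$ be the Hilbert series of $E_e(F)$. The following description is that of the standard modules of \cite{Ka}.

\begin{lemma}\label{lem:springer}
We have $R_e=\H^*(\mathrm BZ(e))$. The $R_e$-modules $E_e(\delta)$, $E_e(\cG)$ and $E_e(\cA_e,\cG)$ are free, of graded ranks $u^{-d_e}$, $p_e(u)$ and $p_e(u)$. Moreover $\Fil^*$ is generated over the tautological ring in codimensions $<mc$.
\end{lemma}

\begin{proof}
Work on $\g/G$, and let $F$ be the Springer sheaf or the constant sheaf. Both $\Hom^*(F,\IC(\cO_e))$ and $\Hom^*(F|_{\cO_e},\IC(\cO_e)|_{\cO_e})$ are pure. By \eqref{eq:rightexact}, restriction is a surjection from the first space to the second, and its kernel consists of maps factoring through a complex on the boundary of $\cO_e$. All boundary orbits have connected stabilizers. So, by Lemma~\ref{lem:weights}, the kernel consists exactly of the lower morphisms. This computes $R_e$, $E_e(\delta)$ and $E_e(\cG)=\H_*^{\BM,Z(e)}(\cB_e)$. Duality gives $E_e(\cA_e,\cG)$.

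The module $[\cG,\cA_e]$ is a summand of $\H_T^*\rtimes W$, so it is generated over $\H^*_T$ in degree $0$. Hence $\H_*^{\BM,Z(e)}(\cB_e^k)$, which is the $k$th tensor power of $E_e(\cG)$ over $R_e$, is generated by its top-dimensional classes. These have codimension $md_e<mc$.
\end{proof}

\subsection{Two-sided cells}
Let $\IC_y$, for $y\in W$, be the simple perverse sheaves on $B\backslash G/B$. Let $\ch$ be the induction functor from $B\backslash G/B$ to $G/G$, and $\mathrm{hc}$ its left adjoint. Up to a shift, $\ch(\IC_1)=\cG$. The two-sided cells of $W$ correspond to the special orbits, and Lusztig's function $\mathbf a$ equals $N-d_e$ on the cell of $e$. We use the following results.
\begin{enumerate}[label=(L\arabic*),leftmargin=11mm]
\item If $\IC_z[i]$ is a summand of $\IC_x*\IC_y$, then $|i|\leqslant\mathbf a(z)$ and $\mathbf a(z)\geqslant\mathbf a(x),\mathbf a(y)$. If moreover $\mathbf a(z)=\mathbf a(y)$, then $z$ and $y$ lie in the same cell. We have $\Hom^n(\IC_y,\IC_1)=0$ for $n<\mathbf a(y)$. See \cite[Ch.~13--15]{L2}.
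\item Each unipotent character sheaf is attached to a cell. It occurs in $\ch(\IC_y)$ for some $y$ in this cell, and otherwise only for $y$ of smaller $\mathbf a$-value. If $Z(e)$ is connected, the finite group of the cell of $e$ is trivial, and $\cA_e$ is, up to a shift, the only character sheaf attached to it. See \cite{L1,L3}.
\end{enumerate}

Let $\cC_e$ be the category of complexes whose constituents are shifts of the $\cA_{e'}$ with $e'\leqslant e$. It is stable under Verdier duality and under inversion in $G$. It is also a convolution ideal, even with parameters. That is, if $K\in\cC_e$ and $F$ is a complex on $G/G\times\mathfrak P$ for some stack $\mathfrak P$, then the constituents of $F*K$ have the form $\cA_{e'}\boxtimes F'$ with $e'\leqslant e$. To see this, we may take $K=\ch(\IC_y)$ by (L2). The projection formula gives $F*K=\ch(\mathrm{hc}(F)*\IC_y)$ up to a shift. Since $\mathrm{hc}(F)$ is an iterated extension of complexes $\IC_x\boxtimes F'$, the claim follows from (L1), (L2) and Lemma~\ref{lem:numerics}(a).

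\begin{lemma}\label{lem:mult}
Let $F,F'$ have weights $\leqslant0$.
\begin{enumerate}
\item If $E_e(F)$ is free over $R_e$, then $h_e(F*F')\,h_e(\delta)=h_e(F)\,h_e(F')$.
\item We have $h_e(\cH*F')\leqslant u^{2d_e}h_e(F')$ coefficientwise.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $-*F'$ has a right adjoint, given up to a shift by $K\mapsto\mathbb D(\mathbb DK*\mathrm{inv}^*F')$. This adjoint preserves each $\cC_{e'}$, and it preserves complexes of weights $\geqslant0$. Let $K$ be its value on $\cA_e$, so that $[F*F',\cA_e]=[F,K]$. If $F\to K$ factors through $\cA_{e'}$, then the adjoint map factors through $\cA_{e'}*F'\in\cC_{e'}$. If $F*F'\to\cA_e$ factors through $\cA_{e'}$, then the adjoint map factors through the value of the right adjoint on $\cA_{e'}$. By Lemma~\ref{lem:weights}, the lower morphisms on the two sides therefore correspond. Thus $E_e(F*F')=E_e(F,K)$.

The composition map $E_e(\cA_e,K)\otimes_{R_e}E_e(F)\to E_e(F,K)$ is bijective whenever $K$ is a pure object of $\cC_e$. By Lemma~\ref{lem:weights} and right exactness, it is bijective for our $K$. Comparing the result for $F$ and for $\delta$ gives (a).

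For (b), let $\mathrm m:G^2/G\to G/G$ be the multiplication and $q:G^2/G\to(G/G)^2$ the projection. Let $\iota:G/G\to(G/G)^2$ be the map $A\mapsto(A,A^{-1})$. Put $n=\dim G$ and $\Theta=\iota_!\Q(2n)[4n]$. Then $\cH=\mathrm m_!q^*\Theta$, so $[\cH,K]=[\Theta,q_*\mathrm m^!K]$.

Up to a shift, the Verdier dual of $q_*\mathrm m^!K$ is $\Theta*\mathbb DK$, where the second variable is a parameter. By the ideal property and the symmetry in the two variables, the constituents of $q_*\mathrm m^!K$ are shifts of $\cA_{e'}\boxtimes\cA_{e''}$ with $e',e''\leqslant e$. By Lemma~\ref{lem:weights}, the space $[\cH,K]$ is spanned by composites $\cH\to\cA_{e'}*\cA_{e''}\to K$, in which the first map is induced by an element of $[\Theta,\cA_{e'}\boxtimes\cA_{e''}]$. Such a composite is lower unless $e'=e''=e$.

By self-duality, $[\Theta,\cA_e\boxtimes\cA_e]=[\cA_e,\cA_e]$. So each element of this space is the coevaluation, which has degree $0$, followed by an endomorphism of one factor. Hence the coevaluation induces a surjection $E_e(\cA_e*\cA_e,K)\to E_e(\cH,K)$. By (a) and Lemma~\ref{lem:springer}, its source has Hilbert series $u^{2d_e}h_e(F')$.
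\end{proof}

\begin{lemma}\label{lem:exhaust}
Every class in $\PH^j(\fX)\subset[F_M,\cG]$ is a sum of composites of pure morphisms through the complexes $\ch(\IC_y)$ with $m(N-\mathbf a(y))\leqslant j$.
\end{lemma}

\begin{proof}
Up to shifts, $[F_M,\ch(\IC_y)]=\H^*_{B,\pure}(M,\mu^!\IC_y)$. For a $B$-stable locally closed subset $M'\subset M$, consider the map
$$\bigoplus_y\ [\IC_y,\IC_1]\otimes\H^*_{B,\pure}(M',\mu^!\IC_y)\to\H^*_{B,\pure}(M',\mu^!\IC_1),$$
where $y$ runs over the elements in the statement. We must show that it is surjective in codimensions $\leqslant j$ for $M'=M$. By \eqref{eq:rightexact}, we may take $M'=M_{\mathbf w}$ instead. By the Gysin sequence, reduction modulo $\H^{>0}_T$ turns equivariant pure parts into non-equivariant ones. So, by Nakayama's lemma, we may forget the equivariance. By Lemma~\ref{lem:coord}, we may then replace $\mu:M_{\mathbf w}\to G/B$ by $\beta:\A^\ell\to G/B$.

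The space $\A^\ell$ is open in the twisted product of the Schubert varieties of the $2m+2$ elements \eqref{eq:blocks}. By \eqref{eq:rightexact}, every pure class in $\Hom^n(\beta_!\Q[\ell],\IC_1)=\H^\BM_{\ell-n}(\beta^{-1}(B))$ factors through the convolution of the corresponding $2m+2$ intersection complexes. By (L1), this convolution is a sum of terms $\IC_y[i]$ with $|i|\leqslant(2m+1)\mathbf a(y)$. Such a term contributes only if $n\geqslant\mathbf a(y)-(2m+1)\mathbf a(y)=-2m\,\mathbf a(y)$. By \eqref{eq:codim}, the codimension of the class is then $mN+n/2\geqslant m(N-\mathbf a(y))$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bound}}
Filter $[F_M,\cG]$ by the subspaces of morphisms factoring through the $\cA_{e'}$ with $e'\leqslant e$. By Lemmas~\ref{lem:exhaust} and~\ref{lem:numerics} and by (L2), this filtration is exhaustive in the stated degrees. The subquotient indexed by $e$ is a quotient of $E_e(\cA_e,\cG)\otimes_{R_e}E_e(F_M)$. By Lemmas~\ref{lem:springer} and~\ref{lem:mult}, its Hilbert series is at most
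$$p_e\cdot u^{2gd_e}\,(u^{d_e}p_e)^{k-1}\cdot u^{-d_e}r_e=u^{md_e}\,p_e^k\,r_e .$$
Now compare with \eqref{eq:Fil}.\qed

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both algebras are evenly graded, by Proposition~\ref{prop:cells} and Lemma~\ref{lem:ss}. Part (a) follows from Proposition~\ref{prop:surj}, Corollary~\ref{cor:strict} and the purity of $\H^*(\fY_\xi)$.

Call $j$ \emph{admissible} if $j<mc$, or if $j=mc$ and $\Phi$ is irreducible. We prove, by induction on the semisimple rank, that for admissible $j$
\begin{equation}\label{eq:claim}
\spe:\PH^j(\fX)\to\PH^j(\fY)\ \text{ is injective, with image }\Fil^j.
\end{equation}
By induction and Lemma~\ref{lem:numerics}(c), the hypothesis of Lemma~\ref{lem:unstable} holds for every admissible $j$.

First let $j<mc$. By Proposition~\ref{prop:cells}, the monodromy on $\H^{2j}_\pure(\fX_t)$ is trivial. By the invariant cycle theorem and (a), the space $\PH^j(\fX)$ surjects onto $\H^{2j}(\fY_\xi)$. By Lemma~\ref{lem:unstable}, it then surjects onto $\PH^j(\fY)=\Fil^j$. Next let $j=mc$. The image of $\spe$ is a module over the tautological ring, so it contains $\Fil^{mc}$ by Lemma~\ref{lem:springer}. In both cases, Proposition~\ref{prop:bound} gives \eqref{eq:claim}.

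Let $j$ be admissible, and let $\H^{2j}_{\mathrm{inv}}\subset\H^{2j}_\pure(\fX_t)$ be the monodromy invariant part. It is the image of $\PH^j(\fX)$. Suppose that $\gamma\in\PH^j(\fX)$ maps to zero in $\H^{2j}(\fY_\xi)$. By Lemma~\ref{lem:unstable}, we have $\spe(\gamma)=\spe(\gamma')$ for some $\gamma'$ vanishing on $\fX_t$. By \eqref{eq:claim}, $\gamma=\gamma'$. So $\spe$ is injective on $\H^{2j}_{\mathrm{inv}}$. The same lemma shows that $\Fil^j$ contains the kernel of $\PH^j(\fY)\to\H^{2j}(\fY_\xi)$. We obtain an exact sequence
\begin{equation}\label{eq:final}
0\to\H^{2j}_{\mathrm{inv}}\to\H^{2j}(\fY_\xi)\to\PH^j(\fY)/\Fil^j\to0 .
\end{equation}

For $j<mc$, the first term is the whole pure part and the last term vanishes. This proves (b). For $j=mc$, the last term has dimension $b^k$. By Proposition~\ref{prop:cells}, the first term has codimension $\eta\nu^{k-1}$ in the pure part. Together with (a), this proves (c).
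\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Use \eqref{eq:final} with $j=mc$, and note that tautological classes are monodromy invariant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SV}]
Take $G=GL_r$ and $k=1$, so that $c=\infty$. The spaces $\H^*_\pure(\fX_t)$ form a constant $W$-equivariant local system on $S^\circ$. The isomorphism $\spe$ is $W$-equivariant, because $\cV\to S^{(2)}$ is $W$-equivariant over the regular locus.

The point $t=e^{-2\pi id/r}\cdot1$ is generic and fixed by $W$. On the fibre over $t$, the group $W$ acts through the Springer sheaf, whose sign component is the skyscraper sheaf at $t$, shifted by $[-2N](-N)$ \cite{BM}. Hence $\H^{2j}_\pure(M^B(r,d))$ has the same dimension as the sign component of $\H^{2j+2N}(Y_\xi)$.

Now $Y_\xi$ is the generic quiver variety of the $g$-loop quiver extended by a leg. Its dimension is $2D$, where $D=(g-1)r^2+1+N$. By \cite{HLRV13} and Poincar\'e duality,
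$$\sum_i\dim\H^{2i}(Y_\xi)^{\mathrm{sgn}}\,q^{D-i}=A_{S_g,r}(q).$$
The formula follows.
\end{proof}

\begin{thebibliography}{HLRV13}
\bibitem[Bo]{Bo} M. Bondarko, \emph{Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes}, J. K-Theory 6 (2010).
\bibitem[BM]{BM} W. Borho, R. MacPherson, \emph{Partial resolutions of nilpotent varieties}, Ast\'erisque 101--102 (1983).
\bibitem[Ca]{Ca} R. Carter, \emph{Finite groups of Lie type}, Wiley, 1985.
\bibitem[CG]{CG} N. Chriss, V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[CBV]{CBVdB} W. Crawley-Boevey, M. Van den Bergh, \emph{Absolutely indecomposable representations and Kac--Moody Lie algebras}, with an appendix by H. Nakajima, Invent. Math. 155 (2004).
\bibitem[Da]{Da} B. Davison, \emph{The critical CoHA of a quiver with potential}, Q. J. Math. 68 (2017).
\bibitem[DH]{DH} B. Davison, L. Hennecart, \emph{Tautological generation of preprojective BPS cohomology}, arXiv:2611.16036.
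\bibitem[DLP]{DLP} C. De Concini, G. Lusztig, C. Procesi, \emph{Homology of the zero-set of a nilpotent vector field on a flag manifold}, J. Amer. Math. Soc. 1 (1988).
\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem[Deo]{Deo} V. Deodhar, \emph{On some geometric aspects of Bruhat orderings I}, Invent. Math. 79 (1985).
\bibitem[GKNW]{GKNW} S. Giannini, M. Kamgarpour, G. Nam, B. Whitbread, \emph{Counting points on generic character varieties}, arXiv:2409.04735.
\bibitem[HLRV11]{HLRV11} T. Hausel, E. Letellier, F. Rodriguez-Villegas, \emph{Arithmetic harmonic analysis on character and quiver varieties}, Duke Math. J. 160 (2011).
\bibitem[HLRV13]{HLRV13} T. Hausel, E. Letellier, F. Rodriguez-Villegas, \emph{Positivity for Kac polynomials and DT-invariants of quivers}, Ann. of Math. 177 (2013).
\bibitem[HRV08]{HRV08} T. Hausel, F. Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. 174 (2008).
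\bibitem[Ka]{Ka} S. Kato, \emph{An algebraic study of extension algebras}, Amer. J. Math. 139 (2017).
\bibitem[Ki]{Ki} F. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton Univ. Press, 1984.
\bibitem[L1]{L1} G. Lusztig, \emph{Character sheaves I--V}, Adv. Math. (1985--86).
\bibitem[L2]{L2} G. Lusztig, \emph{Hecke algebras with unequal parameters}, CRM Monograph Series 18, 2003.
\bibitem[L3]{L3} G. Lusztig, \emph{Truncated convolution of character sheaves}, arXiv:1308.1082.
\bibitem[MN]{MN} K. McGerty, T. Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. 212 (2018).
\bibitem[Me]{Me} A. Mellit, \emph{Toric stratifications of character varieties}, Publ. Math. IH\'ES (2025).
\bibitem[Sa]{Sa} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).
\bibitem[SV]{SV} O. Schiffmann, E. Vasserot, \emph{On the pure part of the cohomology of character varieties}, arXiv:2611.18560.
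\bibitem[Su]{Su} T. Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.
\end{thebibliography}
\end{document}
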